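\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ver}{\mathsf V}
\newcommand{\T}{\mathsf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\bS}{\mathbf S}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Dwork congruences for quiver varieties]{Dwork congruences and Hodge numbers for vertex functions of quiver varieties}
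\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small\noindent{\it Key words\/}: Vertex functions; Nakajima quiver varieties; Dwork-type congruences; Superpotentials; Variations of Hodge structure.\par}

\begin{abstract}
We prove that the vertex function $\Ver(z)$ of an arbitrary Nakajima quiver variety, at small positive equivariant parameters $\la$, is $p$-integral and satisfies Dwork-type congruences modulo all powers of $p$. Here $p$ is any prime such that $(p-1)\la$ is integral and $p$ exceeds twice the dimension of the gauge group. The congruences extend to all descendents, and $\Ver(z)/\Ver(z^p)$ has a $p$-adic analytic continuation. We also attach a superpotential to every quiver, identify the quantum differential equation with the anti-invariant part of its interior cohomology, and compute the Hodge numbers. For small parameters they are the Betti numbers of the quiver variety.
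\end{abstract}

\section{Introduction}

\subsection{}
Let $X$ be a Nakajima quiver variety with gauge group $G$. Counting quasimaps from $\PP^1$ to $X$, with a tautological class $\tau$ inserted at $0$, produces the vertex function with descendent $\tau$ \cite{Oko17}. It is a power series in the K\"ahler variables $z$ and depends on equivariant parameters $\la$. We write $\om$ for the weight of the symplectic form. For $X=T^*\PP^{n-1}$ one obtains the hypergeometric series whose congruences were found by Dwork \cite{Dwo69}.

Smirnov and Varchenko \cite{SV23} raised the question of the arithmetic of these curve counts, and proved Dwork-type congruences for $T^*\mathrm{Gr}(k,n)$. Kartik and Smirnov \cite{KS25} gave a $q$-deformation. The related Frobenius structures were studied for $T^*\PP^{n-1}$ in \cite{Smi24}, and for toric Fano varieties and Grassmannians in \cite{BPS25}.

The proof in \cite{SV23} uses that the $3D$-mirror of $T^*\mathrm{Gr}(k,n)$ is again a quiver variety. This turns the vertex function into a constant term, to which the method of \cite{MV16} can be adapted. A general quiver has no such mirror quiver. Its vertex function is a sum whose denominators cancel only after summation, so that even $p$-integrality is not visible.

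\subsection{}
In this paper we treat all quivers. Call $\la$ {\it positive} if $\om<1$ and every oriented cycle of the doubled framed quiver has positive weight. Call it {\it small} if, in addition, all weights of $TX$ along the fixed locus $X^\la$ have absolute value less than $1$. Every positive $\la$ becomes small after rescaling.

Exactly one component $F_0$ of $X^\la$ has no negative weights. Let $\Ver^\tau(t;z)\in\Q(t)[[z]]$ be the vertex function with parameters $t\la$, restricted to a point of $F_0$. Put
$$
\Ver^\tau(z)=\Ver^\tau(1;z),\qquad \T^\tau_s(z)=\Ver^\tau(1-p^s;z),\quad s\geq0,
$$
and omit $\tau$ when $\tau=1$.

\begin{thm}[Corollary \ref{cor:dwork} and Theorem \ref{thm:cont}]\label{thm:A}
Let $\la$ be small, and let $p>2\dim G$ be a prime such that $(p-1)\la$ is integral. For every descendent $\tau$ with integer coefficients, the series $\Ver^\tau(z)$ and $\T^\tau_s(z)$ lie in $\Z_p[[z]]$. For all $s\geq1$,
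$$
\frac{\T_{s+1}(z)}{\T_s(z^p)}\equiv\frac{\T_s(z)}{\T_{s-1}(z^p)}\equiv\frac{\Ver(z)}{\Ver(z^p)},
\qquad
\frac{\T^\tau_s(z)}{\T_s(z)}\equiv\frac{\Ver^\tau(z)}{\Ver(z)}\pmod{p^s}.
$$
The ratios $\Ver(z)/\Ver(z^p)$ and $\Ver^\tau(z)/\Ver(z)$ continue analytically to the part of the closed unit polydisc lying over the complement of a hypersurface modulo $p$.
\end{thm}

For cotangent bundles of partial flag varieties of type $A$ this covers all rational $0<\om<1$. For the Hilbert scheme of $n\geq2$ points in $\C^2$ it covers all rational $0<t_1,t_2<1/n$.

\subsection{}
Congruences of this kind are expected of the period of a variation of Hodge structure whose top Hodge number is $1$. Our second theorem exhibits this variation. From the quiver we construct a family $Y_z$ of $n$-dimensional affine varieties, with an action of the Weyl group $W$ of $G$ and a superpotential $\Phi$. For a component $F$ of $X^\la$ put
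$$
\iota(F)=-\sum_\chi\lfloor\chi\rfloor,
$$
where $\chi$ runs over the weights of $TX$ along $F$.

\begin{thm}[Theorem \ref{thm:hodge}]\label{thm:B}
Let $\la$ be positive and non-resonant. The connection spanned over $\C(z)$ by the descendent vertex functions is isomorphic to the $W$-anti-invariant part of
$$
\operatorname{Im}\big(H^n_c(Y_z,\Phi)\to H^n(Y_z,\Phi)\big).
$$
It underlies a polarizable complex variation of Hodge structure of rank $\dim H^*(X)$. Up to a shift of the index, its Hodge numbers are
\begin{equation}\label{eq:hodge}
\sum_k h_k\,q^k=\sum_{F\subset X^\la}\ \sum_k\dim H^{2k}(F)\,q^{\iota(F)+k}.
\end{equation}
If $\la$ is small, then $h_k=\dim H^{2k}(X)$, and the Hodge filtration is the filtration by the degree of descendents.
\end{thm}

Non-resonance excludes finitely many points of each segment $\{t\la:0<t\leq1\}$. The connection in the theorem is the quantum differential equation of $X$, written in the frame of descendents; see \cite[Section 7]{Oko17} and \cite[Section 1.1]{DKK26}.

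Earlier results in this direction include the Hodge numbers of hypergeometric equations \cite{Fed18}, the mirror integrals for hypertoric varieties \cite{MS13}, and the invariant Hermitian form for the Hilbert scheme \cite{OP10}. For KZ equations there are the integrals of \cite{SV91} and the motives studied in \cite{BF26}. Etingof and Varchenko \cite{EV24} study quantum connections as quasi-motivic pencils.

\subsection{}
We write the vertex function as a Weyl antisymmetrization of an abelian hypergeometric series. Splitting the summation index modulo $p$ expresses this series through similar series in $z^p$. These have rational descendents and come with negative powers of $p$. The main step, Proposition \ref{prop:level}, shows that the terms with negative powers vanish, and that the terms with no power of $p$ are proportional to the vertex function.

It rests on Lemma \ref{lem:flat}. There we use the vanishing cycles of the moment map potential to show that an intersection form on toric varieties factors through $H^*(X^\la)$. The same lemma gives Theorem \ref{thm:B}.

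Several ingredients come from elsewhere. Rational descendents were introduced in \cite{AO17}. Step 1 of Lemma \ref{lem:flat} adapts the argument of Martin \cite{Mar00}. The pairing of Section \ref{sec:pair} is a version of the toric residue pairings of \cite{SzV04,BH24}. Varying the exponents $p$-adically is Dwork's idea. The family $Y_z$ is a Hori--Vafa mirror \cite{HV00} of an abelian theory, and Proposition \ref{prop:double} is the factorization of its sphere partition function, found in physics in \cite{BC15,DGLL13}.

\subsection{}
Our results have the following limits. We use the standard stability condition. Theorem \ref{thm:A} omits the primes $p\leq2\dim G$, whereas for Grassmannians \cite{SV23} has no such bound. Our $\T_s(z)$ are polynomials for $T^*\PP^{n-1}$, but we do not prove this in general. We prove instead that the ratios in Theorem \ref{thm:A} are rational functions modulo every $p^s$.

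\section{Vertex functions of quiver varieties}

\subsection{}
Fix a finite quiver with vertex set $I$, loops allowed, and dimension vectors $\mathsf v\neq0$ and $\mathsf w$. Add a vertex $\infty$ with $\mathsf w_i$ arrows to $i$, and add an opposite arrow $h^*$ for each arrow $h$. Let $N$ be the space of representations of dimension $\mathsf v_i$ at $i$ and $1$ at $\infty$, and let $G=\prod GL(\mathsf v_i)$. A representation is stable if it is generated by the line at $\infty$. The quotient $M=N^{st}/G$ is smooth. The moment map $\mu$ is a transversal section of the adjoint bundle on $M$, and its zero locus is $i:X\hookrightarrow M$. We assume $X\neq\emptyset$.

Let $r$ be the rank of $G$, and let $x=(x_1,\dots,x_r)$ be the Chern roots of the tautological bundles $\mathcal V_i$. Let $R\supset R_+$ be the roots and the positive roots, and $\Delta=\prod_{\al>0}\al$. For $d\in\Q^r$, let $\bar d\in\Q^I$ be the vector of sums of coordinates over the vertices. The {\it diagonal} of the torus with coordinates $z_1,\dots,z_r$ is the subtorus on which $z^d=z^{\bar d}$. Inequalities between vectors are componentwise.

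The equivariant parameters are rational numbers $\la_h$ with $\la_h+\la_{h^*}=\om$. We always assume that $\la$ is positive. Then $\om$ and the weights of all loops lie in $(0,1)$.

By \cite{MN18}, the symmetric polynomials in $x$ generate $H^*(X,\Z)$. Hence they generate the equivariant cohomology. By localization they also generate $H^*(X^\la,\Q)$, which has the same dimension as $H^*(X,\Q)$.

\subsection{}
Define a directed graph with vertices $1,\dots,r,\infty$ and set of edges $J=J_0\sqcup J_1$. Put $x_\infty=0$. To an edge $j$ we attach the linear form $b_j=x_{\rm head}-x_{\rm tail}$ and two numbers $\ga_j,\rho_j$.
\begin{itemize}
\item Each matrix entry of an arrow $h$ gives an edge $j\in J_0$, with $\ga_j=\la_h$ and $\rho_j=0$. We omit the diagonal entries of loops, which have $b_j=0$. Let $n_0$ be their number.
\item Each root $\al$ gives an edge $j\in J_1$, with $b_j=-\al$, $\ga_j=-\om$ and $\rho_j=1$.
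\end{itemize}
The edges come in opposite pairs $j,j^*$, so $\sum_jb_j=0$. Also
\begin{equation}\label{eq:J}
|J|=\dim X+2r+3|R|-n_0 .
\end{equation}
By a {\it tree} we mean a spanning tree directed away from $\infty$. If $b_j(d)\geq0$ for all edges of a tree, then $d\geq0$.

A tree $B$ determines $\xi\in\Q^r$ by the equations $\ga_j+b_j(\xi)=0$, $j\in B$. Let $\Xi$ be the set of these points. For $\xi\in\Xi$ put
$$
\ka_j=\ga_j+b_j(\xi),\qquad J_\xi=\{j:\ka_j=0\}.
$$
A number $t$ is {\it non-resonant} if $2t\om\notin\Z$ and, for all $\xi\in\Xi$, the numbers $t\ka_j$ with $\ka_j\neq0$ and $t\al(\xi)$ with $\al(\xi)\neq0$ are not integers. In this case distinct points of $t\Xi$ are incongruent modulo $\Z^r$. We call $\la$ non-resonant if $t=1$ is.

\subsection{}\label{sec:fixed}
Let $L_\xi\subset G$ be the centralizer of $\xi$, with Weyl group $W_\xi$, and let $\Delta_\xi$ be the product of its positive roots. The fixed locus $M^\la$ is the disjoint union of the varieties
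$$
M_\xi=(\C^{J_\xi\cap J_0})^{st}/L_\xi,\qquad \xi\in\Xi/W,
$$
some of which may be empty. By positivity $J_\xi\cap J_0$ has no oriented cycles, so $M_\xi$ is projective. On $M_\xi$, with parameters $t\la$, we have $x=t\xi+\ze$, where $\ze$ are the non-equivariant Chern roots.

The variety $F_\xi=X\cap M_\xi$ is the zero locus of a transversal section of a bundle $\mathcal E$ with Chern roots $-b_j(\ze)$, $j\in J_\xi\cap J_1$. Suppose $F_\xi\neq\emptyset$. The tangent bundle of $X$ is $N$ minus two copies of $\operatorname{Lie}G$, one of them twisted by $\om$. So for any function $\varphi$ on $\Q$ with values in an abelian group,
\begin{equation}\label{eq:tangent}
\frac{\prod_{j\in J_0}\varphi(\ka_j)}{\prod_{\al\in R}\varphi(\al(\xi))\,\varphi(\om+\al(\xi))}
=\prod_\chi\varphi(\chi)\cdot\frac{\varphi(0)^r\varphi(\om)^r}{\prod_{\rm diag}\varphi(\la_h)} .
\end{equation}
Here $\chi$ runs over the weights of $TX$ along $F_\xi$, and the last product is over the $n_0$ omitted entries. If $\la$ is small and $F_\xi=F_0$, all arguments on the right lie in $[0,1)$.

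Write $F_0=F_{\xi_0}$. It contains the limit of a generic point of $X$. We need two consequences.

First, $\bar\xi_0\geq\bar\xi$ whenever $F_\xi\neq\emptyset$. Indeed, paths from $\infty$ generate $\mathcal V_i$ and give Pl\"ucker coordinates. A coordinate which is nonzero at a point of $F_\xi$ has weight $-\bar\xi_i$, and the limit of a generic point keeps the coordinates of least weight.

Second, the point class of $F_0$ is a symmetric polynomial in $\ze$ with integer coefficients. Indeed, it is the restriction of the class of the closure of an attracting fiber over $F_0$.

\subsection{}
Let $(y)_k=\Gamma(y+k)/\Gamma(y)$ for $k\in\Z$. We have
\begin{equation}\label{eq:refl}
(y)_{1-k}\,(-y)_k=(-1)^ky .
\end{equation}
Put $u_j=u_j(x)=t\ga_j+b_j(x)$. Let $\bV^\tau$ be the cohomological vertex function with a symmetric polynomial $\tau(x)$ as descendent \cite[Section 7.2]{Oko17}. We take equivariant parameters $t\la$, and weight $-1$ for the rotation of $\PP^1$.

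The rotation-fixed quasimaps of splitting type $d$ are the zeros of $\mu$ on the stable part of the span of the coordinates with $b_j(d)\geq0$, modulo a parabolic subgroup. Pushing forward to $M$ gives the standard abelianization formula (see \cite{AO17,Web23}):
$$
i_*\bV^\tau=(t\om)^r\prod_{\al\in R}(t\om+\al(x))\sum_{d\in\Z^r}
\frac{z^{\bar d}\,\tau(x-d)\prod_{j\in J_0}(u_j)_{-b_j(d)}}{\prod_{\al\in R}(\al(x))_{-\al(d)}\,(t\om+\al(x))_{-\al(d)}} .
$$
The terms are summed over $W$-orbits of $d$, and in each degree only finitely many orbits give a nonzero class. We replace $z_i$ by $(-1)^{\mathsf v_i-1}z_i$. By \eqref{eq:refl} the formula becomes
\begin{equation}\label{eq:vertex}
i_*\bV^\tau=\frac{(t\om)^r}{\Delta(x)}\sum_{d\in\Z^r}z^{\bar d}\,(\Delta\tau)(x-d)\prod_{j\in J}(u_j)_{\rho_j-b_j(d)} .
\end{equation}
The series $\Ver^\tau(t;z)$ is the component of $\bV^\tau|_{F_0}$ in $H^0(F_0)$.

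\begin{example}
Let $X=T^*\PP^{n-1}$, with weight $0$ on the arrows leaving $\infty$. Then
$$
\Ver(z)=\sum_d\binom{-\om}{d}^nz^d,\qquad \T_s(z)=\sum_d\binom{(p^s-1)\om}{d}^nz^d .
$$
These are the functions of \cite{SV23} for $k=1$, up to the sign of $z$.
\end{example}

\section{Rational descendents}

\subsection{}
Let $t_0\neq0$ be real. A vector $a\in\Z^J$ is {\it $t_0$-admissible} if
$$
\sum_{j\in C}(a_j+t_0\ga_j)>0\quad\text{for every oriented cycle } C\subset J.
$$
It is {\it admissible} if this holds for some $t_0\in(0,1]$. By positivity, $\rho$ is $t_0$-admissible for all $t_0\in(0,1]$. Put $|a|=\sum a_j$. The cycles $\{j,j^*\}$ show that
\begin{equation}\label{eq:lower}
|a|\geq|R_+|\quad\text{for admissible } a.
\end{equation}
For a polynomial $g(x)$ define
$$
S[a,g](x;z)=\sum_{d\in\Z^r}z^d\,g(x-d)\prod_{j\in J}(u_j)_{a_j-b_j(d)},
\qquad
\lev(a,g)=|a|+\deg g-3|R_+| .
$$
We call $(a,g)$ a {\it rational descendent} and $\lev(a,g)$ its {\it level}.

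\subsection{}
Fix $\xi\in\Xi$. For $E\subset J_\xi$, let $A_E$ be the quotient of $\C^E$ by $(\C^*)^r$, with weights $b_j$ and stability $x_1+\dots+x_r$. It is a smooth toric variety whose fixed points are the trees contained in $E$. It is projective if $E$ is acyclic, that is, has no oriented cycle. Its class in $A_{J_\xi}$ is $m_E=\prod_{j\in J_\xi\setminus E}b_j(\ze)$.

Let $\mathcal I_\xi\subset\Q[[\ze]]$ be the ideal generated by the $m_E$ with $E$ acyclic. We extend scalars when needed. Elements of $\mathcal I_\xi$ are classes of compact cycles in $A_{J_\xi}$, so they have an intersection pairing:
$$
\langle\psi m_E,f\rangle_\xi=\int_{A_E}\psi f .
$$
Let $t$ be non-resonant, and expand the term of index $d$ in $S[a,g]$ at $x=t\xi+\ze$. It is a power series divisible by $m_E$, where $E=\{j\in J_\xi:a_j\leq b_j(d)\}$. A cycle in $J_\xi$ has $\sum\ga_j=0$. So if $a$ is $t_0$-admissible for some $t_0$, then $E$ is acyclic and the term lies in $\mathcal I_\xi$.

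We call $d$ {\it active} if $E$ contains a tree. The other terms pair to zero with $\mathcal I_\xi$. The active $d$ are bounded below, so there are finitely many with a given $\bar d$.

We shall also deform $t\ga$ to a generic vector $\ga'\in\C^J$. Then $u_j=\ga'_j+b_j(x)$, and $x_B$ denotes the solution of $u_j=0$, $j\in B$. Suppose that $f,f'$ are holomorphic in $(x,\ga')$ near $(t\xi,t\ga)$, and that each is divisible by $\prod_{j\in J_\xi\setminus E}u_j$ for some acyclic $E$. By localization on $A_E$, the following sum is holomorphic in $\ga'$, and
\begin{equation}\label{eq:cluster}
\lim_{\ga'\to t\ga}\ \sum_{B\subset J_\xi}\frac{f(x_B)f'(x_B)}{\prod_{j\in J_\xi\setminus B}u_j(x_B)}=\langle f,f'\rangle_\xi .
\end{equation}

\subsection{}
Let $\mathcal J_\xi\subset\mathcal I_\xi$ be the subspace of $W_\xi$-antisymmetric series. In this subsection ``symmetric'' refers to $W_\xi$.

\begin{lem}\label{lem:flat}
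For $f\in\mathcal J_\xi$ there is a unique $f^\flat\in H^*(F_\xi)$ such that
\begin{equation}\label{eq:flat}
\int_{F_\xi}f^\flat\psi=\int_{M_\xi}\frac{f}{\Delta_\xi}\,\psi
\end{equation}
for all symmetric $\psi$. With a sign depending only on $\xi$,
\begin{equation}\label{eq:flatpair}
\langle f,f'\rangle_\xi=\pm|W_\xi|\int_{F_\xi}f^\flat f'^\flat .
\end{equation}
The map $f\mapsto f^\flat$ is linear over symmetric series and lowers the degree by $m_\xi=\deg\Delta_\xi+\rk\mathcal E$. It sends $f_\psi=\psi\,\Delta_\xi\prod_{j\in J_\xi\cap J_1}b_j$ to $\pm\psi|_{F_\xi}$.
\end{lem}

\begin{proof}
Regard the edges in $J_1$ as the entries of an extra endomorphism $\phi\in\operatorname{Lie}G$. Let $\tilde F=(\C^{J_\xi})^{st}/L_\xi$, where stability now uses $\phi$ as well as the arrows. This smooth variety contains $M_\xi=\{\phi=0\}$ with normal bundle $\mathcal E^*$.

Consider the function $\mathcal W=\langle\phi,\mu\rangle$ on $\tilde F$. At a critical point $\mu=0$, and $\phi$, extended by zero at $\infty$, commutes with all arrows. Then $\ker\phi$ is a subrepresentation containing the line at $\infty$, so $\phi=0$. Hence the critical locus is $F_\xi$. In the normal directions $\mathcal W$ is the hyperbolic form on $\mathcal E\oplus\mathcal E^*$.

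{\it Step 1. The class $f/\Delta_\xi$ is represented by a compact cycle $c(f)$ in $\mathcal W^{-1}(0)$, and}
$$
c(f)\cdot c(f')=(-1)^{\deg\Delta_\xi}\langle f,f'\rangle_\xi/|W_\xi| .
$$
We may assume $f=\sum_{w\in W_\xi}\sgn(w)\,w(\psi m_E)$, where $E$ is acyclic and $\psi$ is arbitrary. Choose a generic cocharacter $\nu$ with $b_j(\nu)>0$ on $E$. After changing $\psi$ we may enlarge $E$ to $\{j\in J_\xi:b_j(\nu)>0\}$. Then $\C^E$ is stable under the Borel subgroup $B_\nu\subset L_\xi$ defined by $\nu$. Let $\Delta_\nu=\pm\Delta_\xi$ be the product of the roots of $B_\nu$.

The variety $Z=(\C^E)^{st}/B_\nu$ is closed in the flag bundle of $\tilde F$, and lies over the origin of the affine quotient. So it is projective and maps to $\mathcal W^{-1}(0)$. The pushforward of $\psi\cap[Z]$ to $\tilde F$ has class $(-1)^{\deg\Delta_\xi}f/\Delta_\nu$.

By the Iwasawa decomposition, each stable $B_\nu$-orbit meets the level set of the real moment map of $L_\xi$ transversally, in one orbit of the compact torus. Hence $Z$ is the transversal zero locus in $A_E$ of the off-diagonal part of this moment map. Therefore $\int_Z(\cdot)=\int_{A_E}\Delta_\nu\,(\cdot)$. Since $\langle f,f'\rangle_\xi=|W_\xi|\int_{A_E}\psi f'$, the claim follows.

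{\it Step 2. The pairing on $\mathcal J_\xi$ has rank at most $\dim H^*(F_\xi)$.}
The number $c\cdot c'$ is obtained by restricting the class of $c$ to $\mathcal W^{-1}(0)$ and evaluating it on $c'$. Since $c$ is supported in $\mathcal W^{-1}(0)$, the restriction factors through the middle term of
$$
H^*_{\mathcal W^{-1}(0)}(\tilde F)\longrightarrow H^*\big(\mathcal W^{-1}(0),\,R\Gamma_{\{\operatorname{Re}\mathcal W\geq0\}}\Q\big)\longrightarrow H^*(\mathcal W^{-1}(0)).
$$
By the Morse lemma with parameters, the complex of sheaves in the middle is a shifted rank one local system on $F_\xi$. This local system is trivial because the normal form is hyperbolic. So the middle term has dimension $\dim H^*(F_\xi)$.

{\it Step 3.}
For symmetric $\psi$, the class $f_\psi/\Delta_\xi$ is represented by $\psi\cap[M_\xi]$. Its intersection with $c(f)$ is the right-hand side of \eqref{eq:flat}. In particular
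$$
c(f_\psi)\cdot c(f_{\psi'})=(-1)^{\rk\mathcal E}\int_{F_\xi}\psi\psi' .
$$
The $\psi$ generate $H^*(F_\xi)$, and $F_\xi$ is smooth and compact. So the pairing already has rank $\dim H^*(F_\xi)$ on the span of the $f_\psi$. By Step 2, every $f\in\mathcal J_\xi$ is congruent to some $f_\psi$ modulo the radical. Then $f^\flat=(-1)^{\rk\mathcal E}\psi|_{F_\xi}$ satisfies \eqref{eq:flat} and \eqref{eq:flatpair}. Uniqueness and the remaining properties follow from \eqref{eq:flat}.
\end{proof}

Let $a$ be $t_0$-admissible for some $t_0$. For $z$ on the diagonal, define
$$
\bS[a,g]_\xi=\Big(\sum_{w\in W}\sgn(w)\,S[wa,wg](t\xi+\ze;z)\Big)^\flat,
\qquad
\bV[a,g]_\xi=\frac{\bS[a,g]_\xi}{D_\xi},
$$
where
$$
D_\xi=\frac{\Delta(x)}{\Delta_\xi(x)}\prod_{\al:\ \om+\al(\xi)\neq0}(t\om+\al(x)).
$$
The polynomial $D_\xi$ is $W_\xi$-symmetric, invertible at $\ze=0$, and of degree $3|R_+|-m_\xi$. Collecting all $\xi\in\Xi/W$, we obtain a series $\bV[a,g]\in H^*(X^\la)\otimes\Q(t)[[z]][z^{-1}]$.

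Let $x^\delta$ be a monomial whose antisymmetrization is $\Delta$. Restrict \eqref{eq:vertex} to $M_\xi$, divide by the Euler class of the moving part of the normal bundle of $X$, and use \eqref{eq:flat}. This gives
\begin{equation}\label{eq:Vtau}
\bV^\tau=\bV[\rho,x^\delta\tau],\qquad \lev(\rho,x^\delta\tau)=\deg\tau .
\end{equation}

\subsection{}
Let $t$ be non-resonant with $0<|t|\leq1$, and let $F_\xi\neq\emptyset$. Put
$$
a_j=-\lfloor t\ka_j\rfloor\ \ (j\in J_0),\qquad a_j=1-\lceil t\ka_j\rceil\ \ (j\in J_1),\qquad g(t\xi+\ze)=\ze^{\delta_\xi}\psi(\ze).
$$
Here $\ze^{\delta_\xi}$ is a monomial with $W_\xi$-antisymmetrization $\Delta_\xi$, and $\psi$ is $W_\xi$-symmetric and homogeneous of degree $k$. Let $\xi$ run over representatives of $\Xi/W$, and $\psi$ over lifts of a basis of $H^*(F_\xi)$. We call the resulting pairs $(a,g)$ the {\it basic descendents at $t$}. Put $\iota_t(F)=-\sum_\chi\lfloor t\chi\rfloor$.

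\begin{lem}\label{lem:box}
{\rm(i)} The vector $a$ is $t$-admissible. The level of $(a,g)$ is $k+\iota_t(F_\xi)$ if $t>0$, and $k+\codim F_\xi-\iota_{-t}(F_\xi)+r-n_0$ if $t<0$.

{\rm(ii)} Every term $z^{\bar d}$ of $\bS[a,g]_{\xi'}$ satisfies $\bar d\geq t(\bar\xi'-\bar\xi)$. Equality holds only for $\xi'=\xi$ and $d=0$, and that term is $\pm\psi\prod_{j\notin J_\xi}(u_j)_{a_j}$.

{\rm(iii)} The series $\bV[a,g]$ of the basic descendents form a square matrix with nonzero determinant.
\end{lem}

\begin{proof}
(i) The number $a_j+t\ka_j$ lies in $[0,1)$ for $j\in J_0$ and in $(0,1]$ for $j\in J_1$. Its sum over a cycle can vanish only if the cycle lies in $J_\xi\cap J_0$, which positivity excludes. By non-resonance, $\sum_{\al\in R}\lfloor t\al(\xi)\rfloor=\deg\Delta_\xi-|R_+|$. Hence
$$
\lev(a,g)=k-\sum_{j\in J_0}\lfloor t\ka_j\rfloor+\sum_{\al\in R}\Big(\lfloor t\al(\xi)\rfloor+\lfloor t\om+t\al(\xi)\rfloor\Big).
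$$
Now apply \eqref{eq:tangent} to $\varphi(y)=\lfloor ty\rfloor$.

(ii) Let $d$ be active for $wa$ at $\xi'$, with tree $B$. For $j\in B$,
$$
(wa)_j+u_j(t\xi'-d)\leq0\leq(wa)_j+u_j(tw\xi).
$$
Hence $t\xi'-d\leq tw\xi$. By non-resonance, equality forces $\xi'=w\xi$ and $d=0$. The corresponding term is computed by the last statement of Lemma \ref{lem:flat}.

(iii) Rescale the rows by $z^{t\bar\xi}$ and the columns by $z^{-t\bar\xi'}$. By (ii), all exponents become nonnegative, and the constant term is block diagonal and invertible.
\end{proof}

\section{Descendents of level at most zero}\label{sec:pair}

\subsection{}
Let $\ga'\in\C^J$ be generic, and let $S^\vee$ be the series $S$ with parameter $-\ga'$. Define
$$
P=\sum_B\frac{S[a,g](x_B;z)\ S^\vee[a^\vee,g^\vee](-x_B;z)}{\prod_{j\notin B}u_j(x_B)},
$$
where $B$ runs over all trees.

\begin{lem}\label{lem:pair}
Let $a$ be $t_0$-admissible and $a^\vee$ be $(-t_0)$-admissible. Put
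$$
\ell=\deg g+\deg g^\vee+|a|+|a^\vee|-|J|+r .
$$
If $\ell<0$, then $P=0$. If $\ell=0$, then $P$ is independent of $\ga'$ and depends only on the leading forms of $g$ and $g^\vee$. If moreover these forms have integer coefficients, then on the diagonal
$$
P\in\Z\big[z^{\pm1},\,(1-z^{2\beta})^{-1}:0\neq\beta\in\Z^I,\ 0\leq\beta\leq\mathsf v\big].
$$
\end{lem}

\begin{proof}
Consider the terms with indices $d,d^\vee$ and $d+d^\vee=k$. By \eqref{eq:refl}, such a term is $(-1)^{|a^\vee|}$ times the residue at $x=x_B-d$ of
$$
Q_k(x)=g(x)\,g^\vee(-x-k)\prod_{j\in J}\big(u_j+1-a^\vee_j+b_j(k)\big)_{m_j},\qquad m_j=a_j+a_j^\vee-1-b_j(k).
$$
The denominator of $Q_k$ has $-m_j$ linear factors for each edge in $E_k=\{j:m_j<0\}$. So, up to this sign, the coefficient of $z^k$ is the localization formula for an equivariant integral. It is taken over the smooth toric variety with $-m_j$ coordinates of weight $b_j$ for each $j\in E_k$.

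On an oriented cycle $C$ we have $\sum_C(a_j+a_j^\vee)>0$, and hence $\sum_Cm_j>-|C|$. So $E_k$ is acyclic and this toric variety is projective. The degree of the integrand exceeds the dimension by at most $\ell$. This proves the vanishing for $\ell<0$.

For $\ell=0$ the integral is the non-equivariant integral of the leading form, which is an integer when the leading forms are integral. It is the Jeffrey--Kirwan residue, with respect to the vectors $\{b_j\}_{j\in E_k}$, of the leading form of $Q_k$. Since $b_{j^*}=-b_j$, this form depends on $k$ only through a sign character of $\Z^r$. Thus, up to that character, the coefficient depends only on $E_k$. It vanishes unless $E_k$ contains a tree.

The set of $k$ with a given such $E_k$ is bounded below, and is cut out by inequalities on the coordinates and their differences. It is therefore a finite disjoint union of translates of free semigroups generated by vectors with entries $0$ and $1$. Summing geometric series proves the last claim.
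\end{proof}

\subsection{}
The next proposition is the key to the congruences.

\begin{prop}\label{prop:level}
Let $\la$ be small. There is a polynomial $D_0\in\Z[1/|W|][z]$ with $D_0(0)=1$ such that, for all admissible $a$ and all $g\in\Z[x]$, the following holds.

{\rm(i)} If $\lev(a,g)<0$, then $\bV[a,g]=0$.

{\rm(ii)} If $\lev(a,g)=0$, then $\bV[a,g]=c(z)\,\bV^1$, where $c(z)\in\Z[1/|W|][z^{\pm1},D_0^{-1}]$ does not depend on $t$.
\end{prop}

\begin{proof}
Admissibility is an open condition. So there is an interval of non-resonant $t\in(0,1)$ on which $a$ is $t$-admissible. The coefficients of our series are rational in $t$, so it suffices to argue on this interval.

Let $\eta=(a,g)$, and let $\eta^\vee$ be a basic descendent at $-t$, attached to $F$ and to a class $\psi$ of degree $k$. Let $P(\eta,\eta^\vee)$ be $P$ antisymmetrized over $W$ in each argument and restricted to the diagonal. Let $\ga'\to t\ga$. By \eqref{eq:cluster} and \eqref{eq:flatpair},
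\begin{equation}\label{eq:P}
P(\eta,\eta^\vee)=|W|\sum_{\xi\in\Xi/W}\pm\int_{F_\xi}\frac{\bS[\eta]_\xi\ \bS[\eta^\vee]_\xi^{\,*}}{\prod_{j\notin J_\xi}u_j}.
\end{equation}
Here the second series is taken at the parameter $-t$, and $*$ acts by $(-1)^i$ on $H^{2i}$. By Poincar\'e duality and Lemma \ref{lem:box}(iii), $\bV[\eta]$ is determined linearly by these pairings.

By \eqref{eq:J} and Lemma \ref{lem:box}(i), the number $\ell$ of Lemma \ref{lem:pair} is
$$
\ell=\lev\eta-\big(\iota_t(F)+\dim F-k\big).
$$
Since $\la$ is small, $\iota_t(F)$ is the number of negative weights along $F$. So the bracket is nonnegative, and it vanishes only for $F=F_0$ and $k=\dim F_0$. This proves (i).

If $\lev\eta=0$, only one pairing $P_\eta$ can be nonzero. In it we take $\psi$ to be the integral point class of $F_0$ from Section \ref{sec:fixed}. Write $P_1$ for $P_\eta$ when $\eta=(\rho,x^\delta)$. Then $P_1\bV[\eta]=P_\eta\bV^1$, and Lemma \ref{lem:pair} applies to $P_1$ and $P_\eta$ with $\ell=0$.

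We claim that $P_1$ is a power series with constant term $\pm|W|$. The indices active for $\rho$ are nonnegative. By Lemma \ref{lem:box}(ii), the exponents in $\bS[\eta^\vee]_\xi$ are at least $t(\bar\xi_0-\bar\xi)\geq0$. So $P_1$ is a power series, and only the leading terms at $\xi=\xi_0$ contribute to its constant term. By \eqref{eq:P} this term is
$$
\pm|W|\,\frac{\Delta}{\Delta_\xi}\prod_{j\notin J_\xi}\frac{(u_j)_{\rho_j}(-u_j)_{a_j^\vee}}{u_j}\ \Big|_{\ze=0}.
$$
Put $\varphi(y)=\Gamma(ty)/\Gamma(ty-\lfloor ty\rfloor)$ and $\varphi(0)=1$. An edge $j\in J_0$ contributes $\pm\varphi(\ka_j)$. The edge of a root $\al$ contributes $\varphi(\om+\al(\xi))^{-1}$. A factor $t\al(\xi)$ of $\Delta/\Delta_\xi$ equals $\pm\varphi(\al(\xi))^{-1}\varphi(-\al(\xi))^{-1}$. Since $\varphi=1$ on $[0,1)$, the product is $\pm1$ by \eqref{eq:tangent}. This proves the claim.

Thus $c=P_\eta/P_1$. As the interval varies, only finitely many series $P_1$ occur. Let $D_0$ be the product of the $1-z^{2\beta}$ and of the numerators of these $P_1$, normalized by $D_0(0)=1$.
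\end{proof}

\section{Dwork-type congruences}

\subsection{The main theorem}
In this section and the next, $\la$ and $p$ are as in Theorem \ref{thm:A}, and $\xi=\xi_0$. Then $p$ is odd, $p\nmid|W|$, and $(p-1)\xi\in\Z^r$. Let
$$
\mathcal C=\Big\{(1-p)\sum_{i\geq0}\ep_ip^i:\ \ep_i\in\{0,1\}\Big\}\subset\Z_p .
$$
This set contains $1$ and all the numbers $1-p^s$. For $t\in\mathcal C$ with first digit $\ep=\ep_0$, define $t'\in\mathcal C$ by
\begin{equation}\label{eq:digit}
t=pt'-\ep(p-1).
\end{equation}

\begin{thm}\label{thm:dwork}
Let $\tau\in\Z[x]^W$. The coefficients of $\Ver^\tau(t;z)$ have no poles on $\mathcal C$ and take values in $\Z_p$ there. Modulo $p^s$, the series
$$
\frac{\Ver(t;z)}{\Ver(t';z^p)}\qquad\text{and}\qquad\frac{\Ver^\tau(t;z)}{\Ver(t;z)}
$$
depend only on the class of $t\in\mathcal C$ modulo $p^s$.
\end{thm}

We first record the consequences.

\begin{cor}\label{cor:dwork}
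The integrality statements and the congruences of Theorem \ref{thm:A} hold. The coefficients of $\T^\tau_s(z)$ converge $p$-adically to those of $\Ver^\tau(z)$. For $s\geq1$,
$$
\Ver(z)\equiv\prod_{i=0}^\infty\frac{\T_s(z^{p^i})}{\T_{s-1}(z^{p^{i+1}})}\pmod{p^s}.
$$
\end{cor}

\begin{proof}
We have $1'=1$ and $(1-p^s)'=1-p^{s-1}$. The numbers $1$, $1-p^s$ and $1-p^{s+1}$ are congruent modulo $p^s$. The convergence follows from the continuity of the coefficients on $\mathcal C$. Finally, $\Ver(z)=\prod_{i\geq0}\Ver(z^{p^i})/\Ver(z^{p^{i+1}})$.
\end{proof}

\subsection{Splitting a Pochhammer symbol}
Morita's function satisfies $\Gamma_p(y+1)=-y\Gamma_p(y)$ if $|y|_p=1$, and $\Gamma_p(y+1)=-\Gamma_p(y)$ otherwise. Also $\Gamma_p(1+y)\Gamma_p(-y)=\pm1$. For $c\in\Z$, the function $\Gamma_p(c+py)$ is a power series in $y$ whose $k$-th coefficient has valuation at least $(1-\theta)k$, where $\theta=\frac1p+\frac1{p-1}$. See \cite[Section 2]{BPS25} for $c=0$; the general case follows from the functional equation. Since $p>2\dim G$,
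\begin{equation}\label{eq:theta}
\theta\,(|R|+1)<1 .
\end{equation}

Let $y=py'-\nu$ with $\nu\in\Z$. For all $k\in\Z$,
\begin{equation}\label{eq:split}
(y)_k=(-1)^k\,\mathsf N\;p^{k'}(y')_{k'}\,\Gamma_p(y+k),\qquad k'=\lceil(k-\nu)/p\rceil,
\end{equation}
where $\mathsf N$ does not depend on $k$. Indeed, both sides are multiplied by $y+k$ when $k$ increases by $1$.

Write $\mathsf N(\ka)$ for $\mathsf N$ when $y=t\ka$, $y'=t'\ka$ and $\nu=\ep(p-1)\ka$. Setting $k=0$ shows that $\mathsf N(\ka)=\Gamma_p(t\ka)^{-1}$ is a unit for $0\leq\ka<1$, and that $\mathsf N(0)=1$. Multiplying \eqref{eq:split} for $(\ka,k=1)$ and for $(-\ka,k=0)$, and using \eqref{eq:refl}, we get
\begin{equation}\label{eq:Nrefl}
\mathsf N(\ka)\,\mathsf N(-\ka)=\pm\,t/(pt'),\qquad \ka\neq0 .
\end{equation}

\subsection{The Frobenius recursion}
For admissible $a$, let $n(a)\in\Z^I$ be the componentwise minimum of $\bar d$ over all $d$ which are active at $\xi$ for some $wa$. If there is no such $d$, the series below is zero. Put
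$$
\Lambda_t[a,g]=z^{-n(a)}\cdot\big(\text{the component of }\bV[a,g]_\xi\text{ in }H^0(F_0)\big)\in\Q(t)[[z]].
$$
We have $n(\rho)=0$ and $\Lambda_t[\rho,x^\delta\tau]=\Ver^\tau(t;z)$.

Fix $a$, a non-resonant rational $t\in\Z_p$, and a power of $z$. Then the corresponding coefficient of $\Lambda_t[a,g]$ is $p$-adically bounded as $g$ runs over the monomials. This is because $g(t\xi-d+\ze)\in\Z_p[\ze]$.

\begin{lem}\label{lem:frob}
Let $a$ be admissible and $g$ a monomial. For non-resonant rational $t,t'\in\Z_p$ related by \eqref{eq:digit},
\begin{equation}\label{eq:frob}
\Lambda_t[a,g](z)=U(t)\sum_l c_l\;t'^{\,i_l}\,z^{r_l}\,\Lambda_{t'}[a_l,g_l](z^p).
\end{equation}
Here $U(t)\in\Z_p^\times$ does not depend on $(a,g)$. The remaining data depend only on $(a,g,\ep)$, and have the following properties:
\begin{itemize}
\item $i_l\geq0$, $r_l\geq0$, and $g_l$ is a monomial;
\item $a_l$ is admissible, and $\|a_l\|_\infty\leq\|a\|_\infty/p+K$ for a constant $K$;
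\item $c_l\in\Z_p$ and $c_l\to0$;
\item $c_l\in p\Z_p$, unless $i_l=0$ and $\lev(a_l,g_l)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\ze=p\ze'$ and $x'=t'\xi+\ze'$. Each $d\in\Z^r$ is uniquely of the form
$$
d=pd'+e-\ep(p-1)\xi,\qquad d'\in\Z^r,\quad e\in\{0,\dots,p-1\}^r .
$$
Then $x-d=p(x'-d')-e$. Also $u_j=pu_j'-\ep(p-1)\ka_j$, where $u_j'=t'\ga_j+b_j(x')$. Apply \eqref{eq:split} to each factor of $S[a,g]$, and use $\sum b_j=0$. We obtain
\begin{equation}\label{eq:Ssplit}
S[a,g](x;z)=(-1)^{|a|}\prod_j\mathsf N_j\cdot\sum_ez^{e-\ep(p-1)\xi}\;p^{|a^e|}\,S[a^e,g^e](x';z^p),
\end{equation}
where the series on the right have parameter $t'$, and
$$
a^e_j=\Big\lceil\frac{a_j-b_j(e)-\ep(p-1)\ga_j}p\Big\rceil,\qquad
g^e(x')=g(px'-e)\prod_j\Gamma_p\big(u_j(px'-e)+a_j\big).
$$
The argument of $\Gamma_p$ is $pu_j'$ plus an integer. So $g^e$ is a power series in $(x',t')$ whose coefficients of total degree $k$ have valuation at least $(1-\theta)k$.

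Suppose that $a$ is $t_0$-admissible with $t_0\in(0,1]$, and put $t_0'=(t_0+\ep(p-1))/p\in(0,1]$. On a cycle $C$,
$$
\sum_C(a_j^e+t_0'\ga_j)\geq\frac1p\sum_C(a_j+t_0\ga_j)>0 .
$$
So $a^e$ is admissible. Moreover, $d$ is active for $a$ if and only if $d'$ is active for $a^e$. The construction commutes with the action of $W$ on $(a,g,e)$. Hence
$$
\bar e-\ep(p-1)\bar\xi+p\,n(a^e)-n(a)\geq0 .
$$
These vectors will be the $r_l$.

Antisymmetrize \eqref{eq:Ssplit}, apply $\flat$, and take the component in $H^0$. The product $\prod\mathsf N_j$ is a $W_\xi$-symmetric series in $\ze'$, so by Lemma \ref{lem:flat} only its value at $\ze'=0$ matters. The substitution $\ze=p\ze'$ contributes $p^{-m_\xi}$. The ratio of the values of $D_\xi$ at $t'$ and at $t$ is $(t'/t)^{3|R_+|-m_\xi}$. Apply \eqref{eq:Nrefl} once for each linear factor of $D_\xi$. The total scalar factor becomes
$$
\pm\,p^{-3|R_+|}\,\frac{\prod_{j\in J_0}\mathsf N(\ka_j)}{\prod_{\al\in R}\mathsf N(\al(\xi))\,\mathsf N(\om+\al(\xi))}=p^{-3|R_+|}\,U(t).
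$$
By \eqref{eq:tangent} and the smallness of $\la$, $U(t)$ is a unit.

Now expand $g^e$ in monomials $t'^{\,i}g_l(x')$ of total degree $k$, and put $a_l=a^e$. The resulting sum converges coefficientwise, by the boundedness noted above. Put
$$
m=|a^e|+k-3|R_+|=\lev(a_l,g_l)+i .
$$
By Proposition \ref{prop:level}(i) we may drop all terms of negative level. So $m\geq i\geq0$. By \eqref{eq:lower}, $k\leq m+|R|$. The coefficient $c_l$ therefore has valuation at least
$$
m-\theta k\geq m-\theta(m+|R|).
$$
By \eqref{eq:theta} this bound exceeds $-1$ for $m=0$, is positive for $m\geq1$, and tends to infinity with $m$. Since the valuation is an integer, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dwork}}
The points of $\mathcal C$ with periodic digits are rational numbers in $[0,1]$. Only finitely many of them are resonant. Let $\mathcal C^\circ$ be the set of periodic points whose whole orbit under $t\mapsto t'$ is non-resonant. It is dense in $\mathcal C$.

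We first show that $\Lambda_t[a,g]\in\Z_p[[z]]$ for $t\in\mathcal C^\circ$, admissible $a$ and monomials $g$. Fix an orbit in $\mathcal C^\circ$ and a number $K'\geq2K$. The admissible $a$ with $\|a\|_\infty\leq K'$ form a finite set, which is stable under the recursion.

Let $A$ be the supremum of $|\Lambda_t[a,g](0)|_p$ over this orbit, this set, and all monomials $g$. It is finite. By Proposition \ref{prop:level}(ii), the series of level zero have constant terms in $\Z_p$. So \eqref{eq:frob} gives $A\leq\max(1,A/p)$, and hence $A\leq1$. For $d\neq0$, formula \eqref{eq:frob} expresses the coefficient of $z^d$ through coefficients of smaller total degree. Integrality follows by induction.

The coefficients of $\Lambda_t[a,g]$ are rational functions of $t$, bounded by $1$ on $\mathcal C^\circ$. Hence they are regular and integral on all of $\mathcal C$. This proves the first statement of the theorem. Now put
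$$
\mathsf Y_t[a,g]=\frac{\Lambda_t[a,g]}{\Ver(t;z)},\qquad
\mathsf R_t[a,g]=\sum_lc_l\,t'^{\,i_l}z^{r_l}\,\mathsf Y_{t'}[a_l,g_l](z^p),\qquad \mathsf R_t=\mathsf R_t[\rho,x^\delta].
$$
These series lie in $\Z_p[[z]]$, and their coefficients are continuous on $\mathcal C$. On $\mathcal C^\circ$, the constant term $\mathsf R_t(0)=U(t)^{-1}$ is a unit, and \eqref{eq:frob} gives
\begin{equation}\label{eq:contract}
\frac{\Ver(t;z)}{\Ver(t';z^p)}=\frac{\mathsf R_t(z)}{\mathsf R_t(0)},\qquad \mathsf Y_t[a,g]=\frac{\mathsf R_t[a,g]}{\mathsf R_t}.
\end{equation}
By continuity the same holds on $\mathcal C$.

We prove by induction on $s$ that every $\mathsf Y_t[a,g]$ modulo $p^s$ depends only on $t$ modulo $p^s$. For $s=0$ there is nothing to prove. For $s\geq1$, the class of $t$ modulo $p^s$ determines $\ep$ and the class of $t'$ modulo $p^{s-1}$. The terms of $\mathsf R_t[a,g]$ with $i_l=0$ and level zero do not depend on $t'$, by Proposition \ref{prop:level}(ii). All other terms have $c_l\in p\Z_p$. So, by induction, $\mathsf R_t[a,g]$ modulo $p^s$ depends only on $t$ modulo $p^s$. Now \eqref{eq:contract} completes the induction and proves the theorem. \qed

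\section{Analytic continuation}

\begin{thm}\label{thm:cont}
There is a polynomial $D\in\Z_p[z]$ with $D(0)=1$ such that $\Ver(z)/\Ver(z^p)$ and all $\Ver^\tau(z)/\Ver(z)$, $\tau\in\Z[x]^W$, lie in the $p$-adic closure of $\Z_p[z,D^{-1}]$ in $\Z_p[[z]]$. Hence they extend to uniform limits of rational functions on
$$
\mathfrak D=\{z\in\C_p^I:\ |z_i|_p\leq1,\ |D(z)|_p=1\}.
$$
The extension of $\Ver(z)/\Ver(z^p)$ has absolute value $1$ on $\mathfrak D$.
\end{thm}

\begin{proof}
Take $t=t'=1$. By Proposition \ref{prop:level}(ii), the series $\mathsf Y_1[a,g]$ of level zero lie in $\Z_p[z,D_0^{-1}]$. Since $D_0(z^p)\equiv D_0(z)^p$ modulo $p$, Lemma \ref{lem:frob} shows that $\mathsf R_1$ is congruent modulo $p$ to $H/D_0^m$ for some $m$ and some polynomial $H$. The value $H(0)$ is a unit. Put $D=D_0H/H(0)$, and let $\mathcal A$ be the closure of $\Z_p[z,D^{-1}]$. This ring is stable under $z\mapsto z^p$.

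Suppose that all $\mathsf Y_1[a,g]$ lie in $\mathcal A+p^{s-1}\Z_p[[z]]$. Then all $\mathsf R_1[a,g]$ lie in $\mathcal A+p^s\Z_p[[z]]$, and $\mathsf R_1$ is invertible in this ring. By \eqref{eq:contract}, all $\mathsf Y_1[a,g]$ lie in it too. By induction, all these series belong to $\mathcal A$, and $\mathsf R_1\in\mathcal A^\times$.

Finally, a polynomial which is zero modulo $p$ as a power series is divisible by $p$. So $\mathcal A$ is the $p$-adic completion of $\Z_p[z,D^{-1}]$, and its elements are functions on $\mathfrak D$.
\end{proof}

\section{Integral representations and Hodge numbers}

\subsection{The superpotential}
In this section $\la$ is positive and non-resonant, but need not be small. For $z\in(\C^*)^r$ put
$$
Y_z=\Big\{y\in(\C^*)^J:\ y_j+y_{j^*}=1,\ \ \prod_jy_j^{b_j}=z\Big\},\qquad \Phi=\prod_jy_j^{\ga_j}.
$$
In the coordinates $\sigma_j=y_j/y_{j^*}$, one for each pair of edges, $Y_z$ is a coset of a torus of dimension $n=|J|/2-r$, minus the divisors $D_j=\{\sigma_j=-1\}$. Let $d\mathrm{vol}$ be the invariant volume form of this torus. Put $c_j=\ga_j+\ga_{j^*}\in\{\om,-2\om\}$. These numbers are not integers.

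Choose a smooth projective toric compactification on which all $\sigma_j$ extend to maps to $\PP^1$, and let $\partial$ be its toric boundary. The multiplicative relations between the $\sigma_j$ come from the cuts of the graph. So if $\prod_{k\in C}z_k\neq\pm1$ for all nonempty sets $C$, then $\partial\cup\bigcup D_j$ has normal crossings. We restrict to such $z$.

The cohomology of $Y_z$ twisted by $\Phi$ is an eigenspace in the cohomology of a cyclic cover. By Deligne's theory \cite{Del71}, the interior part
$$
\mathcal H=\operatorname{Im}\big(H^n_c(Y_z,\Phi)\to H^n(Y_z,\Phi)\big)
$$
is a polarizable complex variation of Hodge structure of weight $n$. It is the quotient of $H^n_c$ by the radical of the Hermitian intersection form. Denote its Hodge filtration by $\mathcal F$.

For $a\in\Z^J$ consider the forms
$$
\Omega_a=\prod_{\{j,j^*\}}\Gamma(c_j+a_j+a_{j^*})\cdot\Phi\,y^a\,d\mathrm{vol}.
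$$
Put $\vartheta_k=-z_k\partial/\partial z_k$, and let $\mathbf 1_j$ be the basis vectors of $\Z^J$. Differentiating along $\sigma_j\partial/\partial\sigma_j$ gives, modulo exact forms,
\begin{equation}\label{eq:contig}
\Omega_{a+\mathbf 1_j}=(u_j(\vartheta)+a_j)\,\Omega_a,\qquad \Omega_{a+b(d)}=z^d\,\Omega_a .
\end{equation}
The series $z^{-x}S[a,1]$ satisfy the same relations, and $z^{-x}S[a,g]=g(\vartheta)\,z^{-x}S[a,1]$. In particular, $g(\vartheta)\Omega_a$ is a linear combination with constant coefficients of the $\Omega_{a'}$ with $a'\geq a$ and $|a'|\leq|a|+\deg g$.

A component of $\partial$ corresponds to an integer flow on the graph. The order of $\Phi y^a$ along it is the sum of $\ga_j+a_j$ over a nonempty collection of oriented cycles. So for $1$-admissible $a$ this order is positive, and $\Omega_a$ defines a class in $H^n_c$.

\begin{lem}\label{lem:span}
The classes $\Omega_a$ with $1$-admissible $a$ span $H^n_c(Y_z,\Phi)$. The class $g(\vartheta)\Omega_a$ lies in $\mathcal F^{\,n-k_0-\lev(a,g)}$, where $k_0=3|R_+|+\sum_{\{j,j^*\}}\lfloor c_j\rfloor$.
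\end{lem}

\begin{proof}
Since $c_j\notin\Z$, the groups $H^*_c$ are computed by the complex of twisted forms which are logarithmic of positive order along $\partial$ and have arbitrary poles along the $D_j$. The sheaf of logarithmic forms along $\partial$ is trivial. So each term of the complex is an increasing union of sums of line bundles $\mathcal O(K+\lceil D\rceil)$. Here $K$ is the canonical class, and $D$ is the toric $\Q$-divisor given by the orders of $\Phi y^a$ for large $a$.

This divisor is nef and big, because its polytope is a full-dimensional sum of segments. By Kawamata--Viehweg vanishing, the terms have no higher cohomology. Hence $H^n_c$ is spanned by global $n$-forms. These are spanned by monomials, which are the $\Omega_a$ with $1$-admissible $a$.

The Hodge filtration is computed by the logarithmic subcomplex generated by forms of orders in $(0,1]$, with the filtration by degree \cite{EsV92}. This subcomplex is filtered quasi-isomorphic to the whole complex with the filtration by order of pole \cite[II.3.13]{Del70}. Along $D_j$, the pole of $\Omega_a$ exceeds the allowed order by $\lfloor c_j\rfloor+a_j+a_{j^*}$. Summing over the pairs gives the second claim.
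\end{proof}

\subsection{The Hermitian pairing}
Allow $\ga\in\C^J$ to be arbitrary. Put
$$
\mathcal Z(a,a')=\prod_{\{j,j^*\}}\Gamma(c_j+a_j+a_{j^*})\,\Gamma(c_j+a'_j+a'_{j^*})\int_{Y_z}|y|^{2\ga}\,y^a\,\bar y^{a'}\,|d\mathrm{vol}|^2,
$$
where $|d\mathrm{vol}|^2$ is the product of the area forms $d^2\sigma/|\sigma|^2$ in coordinates on the torus. The integral converges on a nonempty open set of $\ga$, and continues meromorphically. For $1$-admissible $a,a'$ it is holomorphic at our value of $\ga$. There it equals the Hermitian intersection number of $\Omega_a$ and $\Omega_{a'}$, up to a fixed constant. This follows from Stokes' formula, which holds for the continued integral because $c_j\notin\Z$.

\begin{prop}\label{prop:double}
For generic $\ga$ and $0<|z_k|<1$,
$$
\mathcal Z(a,a')=\pi^n\prod_{\{j,j^*\}}\frac{\pi}{\sin\pi c_j}\ \sum_B|z|^{-2x_B}\,S[a,1](x_B;z)\,S[a',1](x_B;\bar z)\prod_{j\notin B}\frac{\Gamma(u_j(x_B))}{\Gamma(1-u_j(x_B))}.
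$$
\end{prop}

\begin{proof}
The factors of an opposite pair of edges grow polynomially in $d$, so the series converge. The term with indices $d,d'$ in the sum is $(-1)^{|a'|}$ times the residue at $x_B$ of
$$
z^{d-x}\,\bar z^{\,d'-x}\prod_j\frac{\Gamma(u_j+a_j-b_j(d))}{\Gamma(1-u_j-a'_j+b_j(d'))}.
$$
Hence the right-hand side, like the left, depends only on $\ga+a$ and $\ga+a'$. Both sides satisfy \eqref{eq:contig} in $z$ and in $\bar z$. So it suffices to treat $a=a'=0$.

The relations \eqref{eq:contig} imply that $\mathcal Z(0,0)$ solves a GKZ system in $z$, and the same system in $\bar z$. The trees give a unimodular triangulation. So for generic $\ga$ the series $I_B(z)=z^{-x_B}S[0,1](x_B;z)$ form a basis of solutions \cite{GKZ89}. Since $\mathcal Z$ is single-valued,
$$
\mathcal Z(0,0)=\sum_BC_B(\ga)\,I_B(z)\,I_B(\bar z).
$$
The coefficients $C_B$ are meromorphic in $\ga$, and invariant under $\ga\mapsto\ga+b(x)$ for $x\in\C^r$. To find $C_B$ we may therefore take $\ga_j=0$ on $B$, and $\ga_j$ small and positive elsewhere. Let $z_1=\dots=z_r\to0$. Then $I_B\to1$ and the other $I_{B'}$ tend to $0$, so $\mathcal Z\to C_B$.

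Use the $\sigma_j$ of the pairs outside $B$ as coordinates on $Y_z$. When they are fixed, $\sigma_j\to0$ for $j\in B$. By H\"older's inequality, the average of $\prod|1+\sigma_j|^{-2c_j}$ over the arguments of the coordinates is at most a constant times $\prod\max(1,|\sigma_j|)^{-2c_j}$. The same holds for a slightly larger power. So we may pass to the limit under the integral. The limit is a product of the integrals
$$
\int_\C|\sigma|^{2\ga_j-2}\,|1+\sigma|^{-2c_j}\,d^2\sigma=\pi\,\frac{\Gamma(\ga_j)\,\Gamma(\ga_{j^*})\,\Gamma(1-c_j)}{\Gamma(1-\ga_j)\,\Gamma(1-\ga_{j^*})\,\Gamma(c_j)} .
$$
Multiplying by $\prod\Gamma(c_j)^2$ gives the stated value of $C_B$.
\end{proof}

\subsection{The mirror theorem}
Let $z$ lie on the diagonal. The group $W$ acts on $Y_z$, preserves $\Phi$, and multiplies $d\mathrm{vol}$ by a character. We twist the action on cohomology by this character, so that $w\Omega_a=\Omega_{wa}$. Let $\mathcal H^-\subset\mathcal H$ be the part on which $W$ acts by the sign. It is a variation of Hodge structure. For $1$-admissible $a$ it has the sections
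$$
\Omega[a,g]=\sum_{w\in W}\sgn(w)\,(wg)(\vartheta)\,\Omega_{wa}.
$$

\begin{thm}\label{thm:hodge}
The rule $\Omega[a,g]\mapsto z^{-x}\bV[a,g]$ is a flat isomorphism from $\mathcal H^-$ to $H^*(X^\la)$ on the universal cover of the punctured unit polydisc. The sections $\Omega[\rho,x^\delta\tau]$, which go to $z^{-x}\bV^\tau$, span $\mathcal H^-$ over $\C(z)$. The numbers $h_k=\dim\operatorname{Gr}_{\mathcal F}^{\,n-k_0-k}\mathcal H^-$ are given by \eqref{eq:hodge}. If $\la$ is small, then $h_k=\dim H^{2k}(X)$, and $\mathcal F^{\,n-k_0-k}$ is generically spanned by the descendents of degree at most $k$.
\end{thm}

\begin{proof}
Specialize Proposition \ref{prop:double} to our $\ga$, using \eqref{eq:cluster} for each term. The passage to the limit in the sum is justified by Cauchy's formula on a small circle of generic parameters. By \eqref{eq:flatpair}, the intersection number of two sections is
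\begin{equation}\label{eq:herm}
\big(\Omega[\eta],\Omega[\eta']\big)=\sum_{\xi\in\Xi/W}\int_{F_\xi}U_\xi\cdot z^{-x}\bV[\eta]_\xi\cdot\overline{z^{-x}\bV[\eta']_\xi},
\end{equation}
where the classes $U_\xi$ are invertible and do not depend on $z$.

By Lemma \ref{lem:span}, the sections $\Omega[\eta]$ span $\mathcal H^-$, on which the intersection form is nondegenerate. By Lemma \ref{lem:box}(iii), the $\bV[\eta]$ span $H^*(X^\la)$ at a generic $z$. At such a point, \eqref{eq:herm} shows that the $\Omega[\eta]$ and the $z^{-x}\bV[\eta]$ satisfy the same linear relations. So the rule is an isomorphism there. It is flat by \eqref{eq:contig}, and extends by parallel transport. The classes $\bV^\tau|_{z=0}=\tau|_{X^\la}$ span $H^*(X^\la)$, which gives the second statement.

The basic descendents at $t=1$ give a generic basis of $\mathcal H^-$. By Lemma \ref{lem:span}, its elements lie in $\mathcal F^{\,n-q_i}$, where $q_i$ is $k_0$ plus the level. Hence
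\begin{equation}\label{eq:ineq}
\sum_iq_i\ \geq\ \sum_qq\,h^{n-q,q}(\mathcal H^-),
\end{equation}
with equality only if the basis is adapted to the filtration.

The same arguments apply to $t=-1$, that is, to the superpotential $\Phi^{-1}$. It gives the complex conjugate variation, a constant $k_0^\vee$, and numbers $q_i^\vee$ with $\sum_iq_i^\vee\geq\sum_q(n-q)\,h^{n-q,q}(\mathcal H^-)$.

We have $k_0+k_0^\vee=3|R|-|J|/2$. Match the degree $k$ at $t=1$ with the degree $\dim F-k$ at $t=-1$, by Poincar\'e duality on each $F$. Then Lemma \ref{lem:box}(i) and \eqref{eq:J} give
$$
q_i+q_i^\vee=3|R|-|J|/2+\dim X+r-n_0=n .
$$
So the sum of the two inequalities is an equality, and \eqref{eq:ineq} is an equality. By Lemma \ref{lem:box}(i), this is \eqref{eq:hodge}.

If $\la$ is small, then $\iota(F)$ is the number of negative weights along $F$. The Bia\l ynicki-Birula decomposition then gives $h_k=\dim H^{2k}(X)$. The descendents of degree at most $k$ lie in $\mathcal F^{\,n-k_0-k}$, by \eqref{eq:Vtau} and Lemma \ref{lem:span}. Their values at $z=0$ span a space of dimension $\sum_{i\leq k}\dim H^{2i}(X)$. So they span $\mathcal F^{\,n-k_0-k}$ generically.
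\end{proof}

In particular, for small non-resonant $\la$ we have $h_0=1$, and $z^{-\bar\xi_0}\Ver(z)$ is a period of the top Hodge line. Proposition \ref{prop:level} is the algebraic form of this fact.

\begin{example}
Let $X$ be the Hilbert scheme of $m\geq2$ points in $\C^2$. For non-resonant $0<t_1,t_2<1/m$, the Hodge number $h_k$ is the number of partitions of $m$ into $m-k$ parts. For any positive non-resonant $(t_1,t_2)$, the monodromy is unitary whenever
$$
\sum_{\square}\Big(\big\lfloor(\mathrm{arm}+1)\,t_1-\mathrm{leg}\cdot t_2\big\rfloor+\big\lfloor(\mathrm{leg}+1)\,t_2-\mathrm{arm}\cdot t_1\big\rfloor\Big)
$$
takes the same value on all partitions of $m$.
\end{example}

\end{document}
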